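\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\sign}{\operatorname{sign}}

\begin{document}

\title{Maximal solutions of the mean field equation on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the mean field equation $\Delta u+\rho\,(Ve^u/\int_M Ve^u-1)=0$ on a closed surface $M$ of unit area. Kowalczyk, Pistoia and Vaira conjectured that, at least in some situations, it has maximal solutions, whose mass concentrates on a curve as $\rho\to\infty$. We prove that if $M$ is not a sphere then at least $2-\chi(M)$ such solutions exist for every metric, every smooth $V>0$ and every sufficiently large $\rho$. No symmetry or nondegeneracy is assumed and no resonant values of $\rho$ are excluded. On the sphere we obtain maximal solutions, again for every $V$ and every large $\rho$, for an open and dense set of metrics containing the round one.
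\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with solutions of the mean field equation
\begin{equation}\label{mf}
\Delta u+\rho\left(\frac{Ve^{u}}{\int_M Ve^{u}}-1\right)=0\quad\text{in } M,\qquad \int_M u=0,
\end{equation}
when $\rho$ is large. Here $(M,g)$ is a smooth, closed, connected surface, orientable or not, and $V$ is a smooth positive function. The metric is scaled to have unit area.

We recall that if $\rho$ stays bounded, solutions can blow up only at finitely many points, each of mass $8\pi$ \cite{BM,Li}. Kowalczyk, Pistoia and Vaira \cite{KPV} found a different behavior for the Dirichlet problem $\Delta u+\lambda^2e^u=0$ in doubly connected planar domains. Along a sequence $\lambda_n\to0$ they constructed \emph{maximal solutions}, whose mass diverges and concentrates on a curve with the one dimensional profile $\log(2\sech^2\eta)$. They conjectured that such solutions also exist, at least in some situations, for \eqref{mf}. The following condition on the curve was derived formally by the same authors and Rybka \cite{KPRV}, who gave symmetric examples.

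\begin{definition}
Let $\gamma\subset M$ be a nonempty finite union of disjoint, smooth, simple closed curves, and let $K_\gamma$ solve
\[
-\Delta K_\gamma=1\quad\text{in } M\setminus\gamma,\qquad K_\gamma=0\quad\text{on }\gamma .
\]
We call $\gamma$ balanced if
\begin{equation}\label{bal}
\partial_nK_\gamma^++\partial_nK_\gamma^-=0\quad\text{on }\gamma .
\end{equation}
Here $n$ is a local unit normal, and the superscripts $\pm$ denote traces from the side into which $\pm n$ points.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Let $M$ be a closed surface other than the sphere and let $g$ be any metric on $M$. There exist a basis of $H_1(M;\mathbb Z_2)$ and, in each of its $2-\chi(M)$ classes, a compact family $\mathcal X$ of balanced simple closed curves with the following property. For every $V$ there is $\rho_0$ such that \eqref{mf} has a solution $u_\rho$ for every $\rho\ge\rho_0$, and every sequence $\rho\to\infty$ has a subsequence along which, for some $\gamma\in\mathcal X$:
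\begin{itemize}
\item[(i)] It holds
\[
\frac{u_\rho}{\rho}\longrightarrow \int_MK_\gamma-K_\gamma\quad\text{uniformly in } M.
\]
\item[(ii)] The density $Ve^{u_\rho}/\int_MVe^{u_\rho}$ is bounded by $C\rho$ and converges, in the sense of measures, to $2|\nabla K_\gamma|\,\mathcal H^1|_\gamma$.
\end{itemize}
In particular there are at least $2-\chi(M)$ distinct maximal solutions for every large $\rho$.
\end{theorem}

\begin{theorem}\label{sphere}
There is a $C^\infty$ open and dense set of metrics on $S^2$, containing the round metric, for which the following holds. There is a compact family $\mathcal X$ of balanced curves, possibly disconnected, such that for every $V$ and every large $\rho$ equation \eqref{mf} has a solution $u_\rho$, with the properties (i) and (ii).
\end{theorem}

The proofs show that across the curve, at the scale $1/\rho$, the solutions have the profile $\log(2\sech^2\eta)$. We do not know whether Theorem \ref{sphere} holds for every metric, and we do not address the part of the conjecture in \cite{KPV} on prescribed Gaussian curvature.

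Let us compare these results with earlier work. Solvability of \eqref{mf} for $\rho\notin8\pi\mathbb N$ is due to Chen and Lin \cite{CL2} in positive genus and to Djadli \cite{Dj} in general. The estimates of \cite{CL1} extend it to large $\rho\in8\pi\mathbb N$. These topological methods do not describe the solutions as $\rho\to\infty$. To our knowledge, concentration on curves for \eqref{mf} was accessible only when the equation reduces to an ODE, as on a flat torus with constant $V$ \cite{RT}.

Concentration on a curve is a resonant phenomenon: eigenvalues of the linearized operator keep crossing zero as the parameter varies. For this reason the constructions in \cite{KPV}, in \cite{DPV} for the Keller--Segel system, and in \cite{MM,DKW} for related problems exclude a sequence of intervals of the parameter. When the curve is free to move, such constructions also rely on its nondegeneracy. In Theorem \ref{main} the curves may be degenerate and need not be isolated. Resonances do occur, at $\rho\approx8\pi m+\int_\gamma2/|\nabla K_\gamma|$, but they do not obstruct existence.

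The proof has three main ingredients. First, \eqref{bal} says that $K_\gamma$ is the modulus of a solution of $-\Delta H=\sign H$ in a flat line bundle. We find $H$ by minimization, and a suitable choice of the bundle makes its zero set connected. Second, we compute the quartic term of the energy on the resonant modes. Its leading order vanishes, because the one dimensional profile belongs to the family of Stuart vortices \cite{St}. For a connected curve the next order is strictly negative. Third, the reduced energy is almost even in the resonant modes. Together with the sign of the quartic term and the Borsuk--Ulam theorem, this gives a critical point for every $\rho$.

Several of the tools have antecedents. Line bundles are used to study nodal lines in \cite{HHOO}, and the minimization in the trivial bundle is the analogue of a Neumann problem in \cite{PW}. The exclusion of singular points by minimality follows an idea of \cite{MW,CKT}. Matched expansions of arbitrary order appear in \cite{ABC}, and the first orders for the Liouville equation are in \cite{So,KPV}. The repeated extension of odd maps comes from the perturbation theory of even functionals \cite{Kr,BB}.

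In section \ref{s2} we solve the free boundary problem. In section \ref{s3} we construct the approximate solution, and in section \ref{s4} we study its linearization. The theorems are proved in section \ref{s5}.

\section{The free boundary}\label{s2}

\subsection{Existence of the free boundary}

Line bundles $\mathbb L$ over $M$ with structure group $\{\pm1\}$ correspond to the elements of $H_1(M;\mathbb Z_2)$, through the zero set of a transverse section. If $\gamma$ represents the class of $\mathbb L$, the $H^1$ sections of $\mathbb L$ are identified with
\[
X_\gamma=\{\psi\in H^1(M\setminus\gamma):\ \psi^++\psi^-=0\text{ on }\gamma\}.
\]
For a section $H$ we set
\[
\mathcal E(H)=\frac12\int_M|\nabla H|^2-\int_M|H|,\qquad \mathcal E^*(H)=\max_c\mathcal E(H+c),
\]
where $c$ runs over the parallel sections. Thus $c\in\R$ if $\mathbb L$ is trivial, and $c=0$ otherwise. We call $H$ \emph{optimal} if it minimizes $\mathcal E^*$ and $\mathcal E(H)=\mathcal E^*(H)$.

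\begin{lemma}\label{free}
Every $\mathbb L$ has optimal sections. The zero set $\gamma$ of an optimal section $H$ is smooth and balanced, and $|H|=K_\gamma$. These zero sets form a family $\mathcal X(\mathbb L)$ which is compact in $C^\infty$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the set of sections $f$ with $|f|\le1$ that are orthogonal to the parallel sections. Let $\|f\|_{-1}$ be the norm dual to the Dirichlet norm. Since $\min_c\int|H+c|=\max_{\mathcal C}\int fH$, we have
\[
\inf\mathcal E^*=-\tfrac12\max_{\mathcal C}\|f\|_{-1}^2 .
\]
The maximum is attained by weak compactness, so optimal sections exist.

Let $H$ be optimal and take $f\in\mathcal C$ with $\int fH=\int|H|$. Then $f$ is a maximizer and $-\Delta H=f$. By strict convexity $f$ is an extreme point of $\mathcal C$, so $|f|=1$ a.e. As $\Delta H=0$ a.e. on $\{H=0\}$, this set is null and $-\Delta H=\sign H$. Hence $\nabla H$ is log-Lipschitz. The section $H$ has zeros, and by the maximum principle it takes both signs near each of them, in a local trivialization. Comparing $f$ with $f-f\mathbf 1_Y$ we get
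\begin{equation}\label{comp}
\|f\mathbf 1_Y\|_{-1}^2\le2\int_Y|H|\qquad\text{whenever } f\mathbf 1_Y\in\mathcal C.
\end{equation}

Fix a zero $x_0$ and write $B_r=B_r(x_0)$. We claim that for small $r$
\begin{equation}\label{key}
|Z|^2\log\frac1r\le C\int_Z|H|\qquad\text{if } Z\subset B_r\text{ and $H$ has one sign on } Z.
\end{equation}
If $\mathbb L$ is nontrivial, let $Z'=\emptyset$. If $\mathbb L$ is trivial, fix a small ball $B'$ around another zero. Since $H$ is Lipschitz and changes sign in $B'$, we have $|B'\cap\{0<\pm H<\tau\}|\ge c\tau$ for small $\tau$. So there is $Z'\subset B'$ with $|Z'|=|Z|$ on which $H$ has the opposite sign and $|H|\le C|Z|$. Now take $Y=Z\cup Z'$ in \eqref{comp}, and test $f\mathbf 1_Y$ with a logarithmic cutoff equal to $1$ on $B_r$ and supported in a fixed small ball. This gives
\[
|Z|^2\log\frac1r\le C\int_Z|H|+C|Z|^2,
\]
and \eqref{key} follows.

Every small circle $\partial B_r$ contains a zero. Otherwise, say, $H>0$ on $\partial B_r$. Then $Z=B_r\cap\{H<0\}$ is nonempty and $H=0$ on $\partial Z$. The Sobolev inequality gives
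\[
\int_Z|\nabla H|^2=\int_Z|H|\le C|Z|\,\|\nabla H\|_{L^2(Z)}.
\]
Thus $\int_Z|H|\le C|Z|^2$, contradicting \eqref{key}.

Suppose that $\nabla H(x_0)=0$. Then $|\nabla H|\le Cr\log\frac1r$ on $\partial B_r$, and Fatou's lemma gives
\[
\liminf_{\tau\to0}\frac{|B_{r_0}\cap\{|H|<\tau\}|}{\tau}\ge\int_0^{r_0}\frac{dr}{Cr\log\frac1r}=\infty .
\]
But by \eqref{key} the quotient is bounded. Hence $\nabla H\ne0$ on $\gamma=\{H=0\}$, and $\gamma$ is $C^{1,\alpha}$.

The Newtonian potential of a smooth density on a $C^{k,\alpha}$ domain is $C^{k+1,\alpha}$ up to the boundary from both sides \cite{Mi}. Applying this repeatedly in isothermal coordinates, we see that $\gamma$ is smooth. Clearly $|H|=K_\gamma$, and \eqref{bal} holds because $H\in C^1$. The optimal sections form a compact set in $C^1$, so all these bounds are uniform.
\end{proof}

\begin{lemma}\label{conn}
If $M\neq S^2$, there is a basis of $H_1(M;\mathbb Z_2)$ such that, for each corresponding bundle $\mathbb L$, all curves in $\mathcal X(\mathbb L)$ are connected. They are also connected for the trivial bundle on $S^2$ if $g$ is close to the round metric.
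\end{lemma}

\begin{proof}
Choose the classes one at a time, each with the least value of $\min\mathcal E$ among the classes outside the span of the previous ones. Let $\gamma\in\mathcal X(\mathbb L)$ for one of them. Some component $\gamma'$ of $\gamma$ has its class outside that span. The function $K_\gamma$ belongs to $X_{\gamma'}$, and by our choice it is an optimal section of the bundle of $\gamma'$. Hence it is $C^1$ in $M\setminus\gamma'$, which forces $\gamma=\gamma'$.

On $S^2$ a balanced curve divides the area in half, and $-2\mathcal E=\int K_\gamma$ is the sum of the torsional rigidities of the two halves. For the round metric, symmetrization and the isoperimetric inequality show that this sum is largest only for hemispheres. When the metrics converge, optimal sections subconverge in $C^1$ to optimal sections. The last assertion follows.
\end{proof}

\subsection{A family of nondegenerate free boundaries}

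The curves just found may be degenerate, so we add a penalization of finite rank. Let $\mathcal Y$ be spanned by finitely many nonconstant eigenfunctions of $\Delta$, let $\Pi$ be the $L^2$ projection onto $\mathcal Y$, and let $\kappa>0$. For $\xi\in\mathcal Y$ consider the problem
\begin{equation}\label{pen}
-\Delta K=a:=1-\kappa(\Pi K-\xi)\ \text{ in } M\setminus\gamma,\qquad K=0=\partial_nK^++\partial_nK^-\ \text{ on }\gamma .
\end{equation}
We only use solutions with $a>0$, so that $K>0$ off $\gamma$ and $|\nabla K|>0$ on $\gamma$. Note that $\int_Ma=1$.

Move $\gamma$ with normal velocity $\sigma$, keeping the equation and the Dirichlet condition. The variation $\psi\in X_\gamma$ of $K$ satisfies $(\Delta-\kappa\Pi)\psi=0$ off $\gamma$ and $\psi^\pm=\mp\sigma|\nabla K|$. Since $\partial_n^2K^++\partial_n^2K^-=-2a$, the variation of $\partial_nK^++\partial_nK^-$ is
\begin{equation}\label{J}
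J\psi^+:=\partial_n\psi^++\partial_n\psi^-+\frac{2a}{|\nabla K|}\psi^+ .
\end{equation}
The operator $J$ is self-adjoint and elliptic of order one on $\gamma$. It is invertible exactly when the quadratic form
\[
Q(\psi)=\int_M|\nabla\psi|^2+\kappa\|\Pi\psi\|^2-\int_\gamma\frac{2a}{|\nabla K|}\psi^2
\]
has trivial kernel on $X_\gamma$. In this case we call the solution \emph{nondegenerate}, and we define $Q^{-1}h\in X_\gamma$ by $Q(Q^{-1}h,\psi)=\int h\psi$ for all $\psi\in X_\gamma$. By the implicit function theorem, applied to normal graphs in $C^{k,\alpha}$, a nondegenerate solution is locally unique and depends smoothly on $\xi$ and $g$.

\begin{proposition}\label{family}
Suppose that all curves in $\mathcal X=\mathcal X(\mathbb L)$ are connected. One can choose $\mathcal Y$, $\kappa$, the closure $D$ of a smooth bounded open subset of $\mathcal Y$, and a smooth family $(\gamma_\xi,K_\xi)_{\xi\in D}$ of nondegenerate solutions of \eqref{pen} with $\gamma_\xi$ connected, so that the following holds. Every minimum point of
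\[
e(\xi)=\mathcal E(K_\xi)+\frac\kappa2\|\Pi K_\xi-\xi\|^2
\]
is interior to $D$, and at such a point $a=1$ and $\gamma_\xi\in\mathcal X$.
\end{proposition}

\begin{proof}
Each $\gamma\in\mathcal X$ solves \eqref{pen} with $\xi=\Pi K_\gamma$ and $a=1$. Let $Q_0$ be the corresponding form without the term in $\kappa$. For a $C^1$ section $\psi$,
\[
\mathcal E(H+\tau\psi)=\mathcal E(H)+\tfrac12\tau^2Q_0(\psi)+o(\tau^2).
\]
Moreover $Q_0(c)<0$ for parallel $c\ne0$. By optimality $Q_0\ge0$ on the space $X^0_\gamma$ of sections that are $Q_0$-orthogonal to the parallel ones.

As $\gamma$ varies in $\mathcal X$, the functions $\psi\in X_\gamma$ with $\|\psi\|=1$ and $Q_0(\psi)\le0$ form a compact subset of $L^2(M)$. None of them is a constant function, because $\psi^+=-\psi^-$. So $\Pi$ annihilates none of them if $\mathcal Y$ is large, and then $Q>0$ on $X_\gamma^0\setminus\{0\}$. If $\mathbb L$ is trivial, $X^0_\gamma$ has codimension one, and $Q(c)<0$ for small $\kappa$, independently of $\mathcal Y$. In both cases $Q$ has trivial kernel.

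By local uniqueness the map $\gamma\mapsto\Pi K_\gamma$ is locally injective on $\mathcal X$. Two distinct functions $K_\gamma$ never differ by a constant. By compactness the map is therefore injective after enlarging $\mathcal Y$. The local branches of solutions now fit together over a small neighborhood $D$ of its image.

We claim that, regarding $K_\xi$ as a section of $\mathbb L$,
\[
e(\xi)\ge\mathcal E^*(K_\xi)+\frac\kappa4\|\Pi K_\xi-\xi\|^2 .
\]
This is clear if $\mathbb L$ is nontrivial. Otherwise write $K_\xi=|H|$, where $-\Delta H=a\sign H$. Integrating, we get $|\int\sign H|\le\kappa\|\Pi K_\xi-\xi\|$. The function $c\mapsto\mathcal E(H+c)$ is concave, uniformly so near $0$, and has derivative $-\int\sign H$ at $0$. Thus $\mathcal E^*(H)-\mathcal E(H)\le C\kappa^2\|\Pi K_\xi-\xi\|^2$, which gives the claim for small $\kappa$. It follows that $e\ge\min\mathcal E^*$, with equality exactly at the points $\Pi K_\gamma$, $\gamma\in\mathcal X$.
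\end{proof}

\subsection{Generic metrics on the sphere}

Consider a nondegenerate solution of \eqref{pen} whose curve has components $\gamma_1,\dots,\gamma_k$. For $q\in\R^k$ choose $\tilde q\in C^\infty(M)$, linear in $q$ and equal to $q_j$ near $\gamma_j$. If $k=1$ we take $\tilde q$ constant. Define the quadratic form
\begin{equation}\label{B}
\mathcal B(q)=\int_M|\nabla\tilde q|^2-\int_M\Delta\tilde q\;Q^{-1}\Delta\tilde q-\frac12\sum_j\beta_jq_j^2,\qquad\beta_j=\int_{\gamma_j}\frac{2a}{|\nabla K|}.
\end{equation}
For a connected curve $\mathcal B(q)=-\frac12\beta_1q^2$ is negative definite.

\begin{lemma}\label{generic}
Let $\mathcal Y=\{0\}$. For an open and dense set of metrics on $S^2$ there is a nondegenerate balanced curve for which no principal minor of $\mathcal B$ vanishes.
\end{lemma}

\begin{proof}
Openness follows from the implicit function theorem. Given $g$, take $H$ and $\gamma$ from Lemma \ref{free}. By Borel's lemma there is $G\in C^\infty(M)$ with $G=0$ and $\partial_nG=\partial_nH$ on $\gamma$, such that $\Delta G$ vanishes to infinite order on $\gamma$. For small $\tau$ the metric
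\[
g_\tau=(1-\tau\sign(H)\Delta G)\,g
\]
is smooth, and $\gamma$ is balanced for it, with $K_\gamma=|H+\tau G|$. The only effect on $Q$ and $\mathcal B$ is that the integrals over $\gamma$ are multiplied by $z=1/(1+\tau)$. Rescaling to unit area has no further effect.

The form $Q_z$ is uniformly coercive for $z\le-1$. By the analytic Fredholm theorem $Q_z^{-1}$ and $\mathcal B_z$ are meromorphic in $z\in\mathbb C$. As $z\to-\infty$ the last term of \eqref{B} dominates, and $\mathcal B_z$ is positive definite. Hence the required properties fail only for a discrete set of $z$.
\end{proof}

From now on we are in one of the following two situations.
\begin{itemize}
\item[(A)] We have the family of connected curves of Proposition \ref{family}.
\item[(B)] $D=\mathcal Y=\{0\}$ and $\mathcal X=\{\gamma\}$, where $\gamma$ is as in Lemma \ref{generic}.
\end{itemize}
By Lemmas \ref{conn} and \ref{generic}, both theorems follow once we construct $u_\rho$ in these situations. All estimates below are uniform in $\xi\in D$.

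\section{The approximate solution}\label{s3}

\subsection{Scaling and local coordinates}

Let $\e=1/\rho$ and
\[
I(\xi,w)=\int_M\Big(\frac12|\nabla w|^2-\e^{-2}e^w+(\e^{-1}+\Delta\log V)w\Big)+\frac\kappa2\|\Pi w+\e^{-1}\xi\|^2 .
\]
At a critical point of $I$ in both variables the last term vanishes, and
\[
\Delta w+\e^{-2}e^w=\e^{-1}+\Delta\log V.
\]
Integration gives $\int e^w=\e$. So $u=w-\log V$, less its mean, solves \eqref{mf}, and $Ve^u/\int Ve^u=\e^{-1}e^w$.

Choose a positive function $\omega$, smooth in $\xi$, such that $\omega=\frac12|\nabla K|$ on $\gamma$ and $\gamma$ is a geodesic of $\hat g=\omega^2g$. The last condition only prescribes $\partial_n\omega$. In the Fermi coordinates $(y,t)$ of $\hat g$,
\[
\hat g=dt^2+\mathcal J^2dy^2,\qquad\mathcal J=1+O(t^2),\qquad K=2|t|+O(t^2).
\]
The total $\hat g$-length of $\gamma$ is $\frac12\int_\gamma|\nabla K|=\frac14\int_Ma=\frac14$. Thus, in both (A) and (B), the length $\ell$ of each component is independent of $\xi$.

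If $\gamma$ is one-sided we identify $(y+\ell,t)$ with $(y,-t)$. All constructions below are invariant under a reversal of $t$, so this case needs no separate treatment.

From here on, unless otherwise stated, $\Delta$, integrals and $L^2$ norms $\|\cdot\|$ refer to $\hat g$. For $v=w-2\log\omega$ the equation $\partial_wI=0$ becomes
\begin{equation}\label{N}
\mathcal N(v):=\Delta v-Pv+\e^{-2}e^v-\e^{-1}h_0-h_1=0.
\end{equation}
The functions $h_0,h_1$ are smooth and independent of $\e$. The operator $P=\kappa\omega^{-2}\Pi$ is symmetric and nonnegative, has a smooth kernel of finite rank, and satisfies $P1=0$. Off $\gamma$ we have $-\Delta K=h_0-PK=\hat a$, where $\hat a=\omega^{-2}a$.

\subsection{The matching problem}

Let $s=t/\e$. Denote by $\mathcal P$ the class of smooth functions $U(y,s)$ with the following property: there are polynomials $U^\pm$ in $s$, with smooth coefficients, such that $U-U^\pm$ and all its derivatives decrease rapidly as $s\to\pm\infty$. This class is closed under products, differentiation and integration in $s$.

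We seek an outer series $\sum_{j\ge-1}\e^jv_j$, with $v_{-1}=-K$ and each $v_j$ smooth up to $\gamma$ from both sides. We also seek an inner series $\sum_{j\ge0}\e^jU_j$, with $U_j\in\mathcal P$ and
\[
U_0=\log(2\sech^2\eta),\qquad\eta=s+\zeta(y).
\]
They are to satisfy the matching conditions
\begin{equation}\label{match}
U_j^\pm(y,s)=\sum_{i=0}^{j+1}\frac{s^i}{i!}\,\partial_t^iv_{j-i}^\pm(y,0).
\end{equation}

The nonlocal term $Pv$ is defined formally by the rule
\[
\int_Mv\varphi\sim\sum\e^j\int_Mv_j\varphi+\sum\e^{j+1}\iint(U_j-U_j^{\sign s})\,(\varphi\mathcal J)(y,\e s)\,dy\,ds,
\]
where $\varphi\mathcal J$ is expanded in $\e$. This gives
\[
Pv+\e^{-1}h_0+h_1\sim\e^{-1}\hat a+\sum_{j\ge0}\e^jb_j,
\]
where $b_j\in C^\infty(M)$ and $b_j-Pv_j$ depends only on $U_0,\dots,U_{j-1}$. The outer equations are $\Delta v_j=b_j$. The inner equation is
\begin{equation}\label{inner}
\partial_s^2U+e^U-\e\hat a(y,0)+\e^2R_\e(U)=0,
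\end{equation}
where $R_\e$ is a series of affine differential operators with coefficients polynomial in $s$. Up to order $j+1$, equation \eqref{inner} involves only $b_0,\dots,b_{j-1}$.

\begin{proposition}\label{formal}
There are series satisfying the outer equations, \eqref{inner} and \eqref{match} to all orders.
\end{proposition}

\begin{proof}
Start with $\zeta=0$ and with the solution $v_0$ of the outer equation equal to $\log8$ on $\gamma$. Dirichlet problems for $\Delta-P$ in $M\setminus\gamma$ are uniquely solvable because $P\ge0$. Suppose that all conditions hold up to order $j$. We will modify $(v_j,U_j)$ and then pass to order $j+1$.

At order $j+1$, equation \eqref{inner} prescribes $(\partial_s^2+e^{U_0})U_{j+1}$ as an element of $\mathcal P$. The homogeneous solutions $\tanh\eta$ and $1-\eta\tanh\eta$ lie in $\mathcal P$. By variation of constants, so does the solution $U_{j+1}$ with zero Cauchy data at $s=0$.

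Let $Y^\pm$ be the right side of \eqref{match} at order $j+1$ without the term $i=0$. The polynomial parts of the inner series and the Taylor expansions of the outer series both solve \eqref{inner} without the term $e^U$, and they agree up to order $j$. Hence $U_{j+1}^\pm-Y^\pm$ is affine in $s$. Denote its slope by $c^\pm(y)$.

Take $\psi\in X_\gamma$, smooth up to $\gamma$, with $(\Delta-P)\psi=0$ off $\gamma$, and put $\sigma=\psi^+/2$. Replace $v_j$ by $v_j-\psi$, and replace $s$ by $s+\e^j\sigma(y)$ in the inner series. This translation commutes with the first three terms of \eqref{inner}, so that equation still holds up to order $j+1$. Since $U_0^\pm=\mp2\eta+\log8$, the polynomial $U_j^\pm$ changes by $\mp2\sigma=-\psi^\pm$. So \eqref{match} persists up to order $j$.

Since $U_0^\pm$ is affine and $\partial_s^2U_1^\pm=\hat a$, the polynomial $U_{j+1}^\pm$ changes by an affine function of slope $\hat a\sigma$. This is true also for $j=0$. The polynomial $Y^\pm$ changes by $-s\,\partial_t\psi^\pm$. Therefore $c^++c^-$ changes by
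\[
\hat a\psi^++\partial_t\psi^++\partial_t\psi^-=\omega^{-1}J\psi^+ .
\]
By nondegeneracy there is a unique $\psi$ for which $c^++c^-=0$. Adding a multiple of $1-\eta\tanh\eta$ to $U_{j+1}$, we get $c^+=c^-=0$. Now \eqref{match} at order $j+1$ is a Dirichlet condition, which together with the outer equation determines $v_{j+1}$.
\end{proof}

\subsection{The global approximation}

Fix an even cutoff function $\chi$, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Let $\chi_\e=\chi(\e^{-3/4}t)$. For $N\ge8$ set
\[
\bar v=\chi_\e\sum_{j=0}^N\e^jU_j(y,t/\e)+(1-\chi_\e)\sum_{j=-1}^N\e^jv_j,
\]
\[
W=\e^{-2}e^{\bar v},\qquad L=-\Delta+P-W.
\]
The function $\bar v$ is smooth on $D\times M$, and $\e\bar v\to-K$ uniformly and in $H^1$.

\begin{lemma}\label{error}
We have $\|\mathcal N(\bar v)\|_\infty\le C_N\e^{N/2}$. Moreover, for every $h\in C^\infty(M)$ there are uniformly bounded smooth functions $\Psi$ such that $L\Psi\to h$ and $\Psi\to Q^{-1}h$ in $L^2$.
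\end{lemma}

\begin{proof}
Write $\langle s\rangle=1+|s|$. By \eqref{match}, $U_j$ and its derivatives are $O(\langle s\rangle^{j+1})$. On the support of $\chi_\e$ we have $\e\langle s\rangle^2\le C\e^{1/2}$, so the exponential of the inner sum is $O(e^{U_0})$. Taylor's formula in $\e$ bounds the error in \eqref{inner} by $C\e^{N+1}\langle s\rangle^{N+2}\le C\e^{3N/4+1/2}$.

On the same set $\sum\e^jU_j^\pm$ differs from the outer sum by a Taylor remainder which, with two derivatives, is $O(\e^{3N/4-1})$. This controls the cutoff errors and the error in $P\bar v$. Where $\chi_\e\ne1$, the functions $U_j-U_j^\pm$ and $e^{\bar v}$ are smaller than any power of $\e$. The first assertion follows.

Now repeat the construction with $h_1-\e^3h$ in place of $h_1$, and call the result $\bar v'$. The terms of order at most $2$ are unchanged. By \eqref{match}, $(U_j'-U_j)^\pm$ has degree at most $j-3$, so $\Psi=\e^{-3}(\bar v'-\bar v)$ is bounded. Subtracting the two equations gives $L\Psi=h+O(\e)$.

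Off $\gamma$, $\Psi$ converges to $\psi=v_3'-v_3$. By the step $j=3$ in the proof of Proposition \ref{formal}, we have $\psi\in X_\gamma$, $(-\Delta+P)\psi=h$ and $\hat a\psi^++\partial_t\psi^++\partial_t\psi^-=0$. This means that $\psi=Q^{-1}h$.
\end{proof}

We call a quantity \emph{negligible} if it is smaller than any prescribed power of $\e$ once $N$ is large enough. Only finitely many powers will be needed, so $N$ is eventually fixed.

\section{The linear problem}\label{s4}

\subsection{The resonant modes}

Write $S=\sech\eta$ and $T=\tanh\eta$. The function $U_1$ satisfies
\begin{equation}\label{U1}
(\partial_\eta^2+2S^2)U_1=\hat a(y,0),
\end{equation}
so its odd part is a multiple of $T$. We absorb this part by redefining $\eta=s+\zeta(y)+\e\zeta_1(y)$ and expanding the inner series in the new variable. From now on $U_1$ is even in $\eta$, and
\[
\e^2W\sim2S^2(1+\e U_1+\cdots),
\]
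with rapidly decreasing coefficients.

Fix a component of $\gamma$, of length $\ell$, and an integer $m$ with $2\pi m-\ell/\e$ bounded. Set
\begin{equation}\label{mu}
\mu_0=\frac1\ell\Big(4\pi m-\frac{2\ell}\e-\iint S^4U_1\,d\eta\,dy\Big),\qquad2\vartheta'(y)=\mu_0+\int S^4U_1\,d\eta,
\end{equation}
with $\vartheta(0)=0$, and
\[
\theta=y/\e+\vartheta(y)-\e\zeta'(y)\eta .
\]
The phase $\theta$ increases by $2\pi m$ around the curve. On functions of $(y,\eta,\theta)$ the derivatives $\e\partial_t$ and $\e\partial_y$ become
\[
\partial_\eta-\e\zeta'\partial_\theta\qquad\text{and}\qquad(1+\e\vartheta')\partial_\theta+\e\zeta'\partial_\eta+\e\partial_y+O(\e^2).
\]
Hence $\e^2(-\Delta-W)\sim L_0+\e L_1+\cdots$, where
\begin{equation}\label{L01}
L_0=-\partial_\eta^2-\partial_\theta^2-2S^2,\qquad L_1=-2\vartheta'\partial_\theta^2-2\partial_y\partial_\theta-2S^2U_1,
\end{equation}
and the later coefficients grow at most polynomially in $\eta$. Integration by parts in $y$ shows that the integral of a nonzero harmonic in $\theta$ against a smooth, rapidly decreasing function of $(y,\eta)$ is negligible.

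\begin{lemma}\label{modes}
There are a real number $\mu=\mu_0+O(\e)$ and a function
\[
\Phi=\chi_\e e^{i\theta}\big(S+\e\Phi_1+\dots+\e^N\Phi_N\big),
\]
with $\Phi_j(y,\eta)$ rapidly decreasing and $\Phi_1$ even in $\eta$, such that $L\Phi-\e^{-1}\mu\Phi$ is negligible.
\end{lemma}

\begin{proof}
The term $P\Phi$ is negligible. On the first harmonic, $L_0=-\partial_\eta^2+1-2S^2$. Its kernel is spanned by $S$, and it is invertible on the rapidly decreasing functions orthogonal to $S$.

Write $\mu=\sum\e^j\mu_j$. The solvability condition at order one is the second equation in \eqref{mu}. The equation at order $j$ determines $\Phi_j$ up to a term $\alpha_j(y)S$. By \eqref{mu}, solvability at order $j+1$ amounts to prescribing the function $2i\alpha_j'+\mu_j$. This determines the constant $\mu_j$ and a periodic $\alpha_j$ of mean zero. Since $L$ is symmetric, the imaginary part of $\mu$ is negligible, and we drop it.
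\end{proof}

For a connected curve, integrating \eqref{N} gives $\iint S^2U_1=0$. Testing \eqref{U1} with $S^2$ then yields $\mu_0=2(8\pi m+\beta_1-\rho)$. These are the resonances mentioned in the introduction.

On each component let $m_0$ be the integer part of $\ell/(2\pi\e)$. Retain the modes with $|m-m_0|\le m_1$, where $m_1$ is fixed so that $|\mu_0|\ge2$ for all other $m$ and all $\xi\in D$. Label the retained modes $(\Phi^\nu,\mu^\nu)$ and set
\[
\phi_A=\operatorname{Re}\sum_\nu A_\nu\Phi^\nu,\qquad E=\{\phi_A:\ A_\nu\in\mathbb C\}.
\]
Consecutive values of $\mu$ on a component differ by $4\pi/\ell+O(\e)$, so at most one of them lies in $[-1,1]$. By this separation and by oscillation, the real and imaginary parts of the $\Phi^\nu$ are mutually orthogonal up to negligible errors. Up to such errors we also have
\begin{equation}\label{quad}
\frac12\langle L\phi_A,\phi_A\rangle=\sum p_\nu|A_\nu|^2,\qquad\int W\phi_A^3=0,\qquad\text{where } p_\nu=\Big(\frac\ell2+o(1)\Big)\mu^\nu .
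\end{equation}
The second identity holds because $\phi_A^3$ contains only odd harmonics of $y/\e$.

A change of origin on $\gamma$ multiplies $\Phi^\nu$ by a constant of modulus one, and a change of orientation conjugates it. So the pairs $(\xi,A)$ form a smooth Euclidean vector bundle $\mathcal V$ over $D$, on which each $|A_\nu|$ is well defined. It is trivial over the sets of a fixed finite cover. Hence it embeds in $D\times\R^d$, with $d$ independent of $\e$.

\subsection{Invertibility on the complement}

Let $\Pi^\perp$ be the orthogonal projection onto $E^\perp$.

\begin{proposition}\label{inv}
For small $\e$ and all $\phi\in H^2\cap E^\perp$,
\[
\|\phi\|+\e^2\|\phi\|_{H^2}\le C\|\Pi^\perp L\phi\| .
\]
\end{proposition}

\begin{proof}
The space $E$ is invariant under $L$ up to negligible errors, and $W\le C\e^{-2}$. So it suffices to exclude a sequence with $\e\to0$, $\xi$ convergent, $\phi\perp E$, $\|\phi\|=1$ and $\|L\phi\|\to0$. Along such a sequence $\|\nabla\phi\|\le C/\e$.

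\emph{Step 1: the outer region.} With $h$ and $\Psi$ as in Lemma \ref{error}, we have $\langle\phi,h\rangle=\langle L\phi,\Psi\rangle+o(1)\to0$. Thus $\phi\rightharpoonup0$, and by elliptic estimates $\phi\to0$ in $H^1$ away from $\gamma$.

Fix a small $\delta>0$ and let $\varphi=\chi(2t/\delta)\mathcal J^{1/2}\phi$. With respect to $dy\,dt$ we have $\|\varphi\|\to1$ and
\begin{equation}\label{cyl}
\mathsf h_y\varphi-\partial_y(\mathcal J^{-2}\partial_y\varphi)=O_{L^2}(1),\qquad\mathsf h_y=-\partial_t^2-W(y,\cdot).
\end{equation}
In this proof the constants are independent of $\delta$, once $\e$ is small in terms of $\delta$.

\emph{Step 2: the normal operator.} Consider $\mathsf h_y$ on $(-\delta,\delta)$ with Dirichlet conditions. Let $\psi\in H_0^1(-\delta,\delta)$ vanish at the point where $\eta=0$. Then
\[
\mathsf q:=\int(\psi_t^2-2\e^{-2}S^2\psi^2)\,dt=\int T^2\big((\psi/T)_t\big)^2dt .
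\]
Integrate $(\psi/T)_t$ from the nearer endpoint on the same side of $\eta=0$. Since $|T|$ increases with $|\eta|$, the Cauchy--Schwarz inequality gives $\sup\psi^2\le2\delta\mathsf q$. Also $\int|W-2\e^{-2}S^2|\,dt\le C$. For small $\delta$ we obtain
\[
\langle\mathsf h_y\psi,\psi\rangle\ge\frac{\mathsf q}2\ge\frac1{8\delta^2}\int\psi^2dt .
\]
By the min-max principle, the second eigenvalue of $\mathsf h_y$ is at least $1/(8\delta^2)$.

The function $z_0=(2\e)^{-1/2}S$ satisfies $(\e^2\mathsf h_y+1)z_0=O(\e)$ in $L^2(dt)$ and is exponentially small at the endpoints. So the first eigenvalue of $\e^2\mathsf h_y$ is $-1+O(\e)$, with a gap of order one. Its positive normalized eigenfunction $z$ satisfies, in $L^2(dt)$ and uniformly in $y$,
\begin{equation}\label{z}
\|z-z_0\|+\|tz\|\le C\e,\qquad\|z_y\|+\|z_{yy}\|\le C.
\end{equation}
The last bound follows by differentiating the spectral projection, since $\e^2W$ has bounded derivatives in $y$.

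\emph{Step 3: the transversal part.} Write $\varphi=\alpha(y)z+\psi$ with $\int\psi z\,dt=0$ for every $y$. Then $\|\alpha\|+\|\psi\|+\e\|\alpha'\|\le C$. Orthogonality and an integration by parts give
\[
\iint\alpha'z\psi_y=-\iint\alpha'z_y\psi=\iint\alpha(z_{yy}\psi+z_y\psi_y).
\]
With \eqref{z} this shows that $|\iint\mathcal J^{-2}(\alpha z)_y\psi_y|\le C(1+\|\psi_y\|)$. Testing \eqref{cyl} with $\psi$, we find
\[
\frac1{8\delta^2}\|\psi\|^2+\frac12\|\psi_y\|^2\le C(1+\|\psi_y\|).
\]
Hence $\|\psi\|\le C\delta$.

\emph{Step 4: the amplitude.} Let $\tilde\alpha=\e\int\mathcal J^{-2}\varphi_yz\,dt$. By \eqref{cyl} and \eqref{z},
\[
\e\alpha'=\tilde\alpha+O_{L^2}(\e),\qquad\e\tilde\alpha'=-\alpha+O_{L^2}(\e).
\]
On a given component let $\vartheta$ correspond to $m_0$. Then $b=(\alpha+i\tilde\alpha)e^{i(y/\e+\vartheta)}$ is bounded in $H^1(0,\ell)$.

Fix $j\in\mathbb Z$ and let $\Phi$ be the mode with $m=m_0+j$. We have $\e^{-1/2}\int\phi\Phi\to0$. Indeed, either the mode is retained and $\phi\perp E$, or $|\mu|\ge1$ and $L\phi\to0$. Since $(2\e)^{-1/2}\Phi=z\,e^{i(y/\e+\vartheta+2\pi jy/\ell)}+o(1)$ in $L^2$, this gives
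\[
\int_0^\ell b\,e^{2\pi ijy/\ell}\,dy\to0 .
\]
All Fourier coefficients of $b$ tend to zero, so $b\to0$ in $L^2$ by the $H^1$ bound. Thus $\alpha\to0$, and Step 3 gives $1\le C\delta$. For small $\delta$ this is a contradiction.
\end{proof}

Being self-adjoint, the operator $\Pi^\perp L$ is invertible on $E^\perp$. We write $\mathcal G=(\Pi^\perp L)^{-1}\Pi^\perp$. Unit vectors of $E$ tend weakly to zero, so Lemma \ref{error} gives
\begin{equation}\label{green}
\mathcal Gh\to Q^{-1}h\quad\text{in } L^2,\qquad h\in C^\infty(M).
\end{equation}

\section{Solution of the nonlinear problem: proofs of the theorems}\label{s5}

\subsection{The reduced energy}

We look for $v=\bar v+\phi_A+\psi$ with $\psi\perp E$. The equation $\Pi^\perp\mathcal N(v)=0$ reads
\[
\psi=\mathcal G\big[\mathcal N(\bar v)-L\phi_A+W(e^{\phi_A+\psi}-1-\phi_A-\psi)\big].
\]
Let $|A|\le\e^5$. By Proposition \ref{inv} and the embedding $H^2\subset L^\infty$, the right side maps the ball $\|\psi\|_{H^2}\le\e^5$ into itself with Lipschitz constant $O(\e)$. Its fixed point is smooth in $(\xi,A)$. Define
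\[
F(\xi,A)=I(\xi,\bar v+\phi_A+\psi+2\log\omega),\qquad F_0(\xi)=F(\xi,0).
\]
If $\nabla_AF=0$, then $\mathcal N(v)\in E$ is orthogonal to $E$, so it vanishes. In that case $\nabla_\xi F=\partial_\xi I$. Hence critical points of $F$ give solutions of \eqref{mf}. Moreover
\begin{equation}\label{lim}
\e^2F_0\longrightarrow e\quad\text{uniformly in } D.
\end{equation}

The contraction argument also applies when the real coordinates of $A$ are complexified. So $F-F_0$ is holomorphic and bounded by $1$ on the complex ball of radius $\e^5$. By Cauchy's estimates, its Taylor term $F_j$ of degree $j$ satisfies $|F_j|\le(C\e^{-5}|A|)^j$.

Omitting $\mathcal N(\bar v)$ and $\Pi^\perp L\phi_A$ changes $F$ on this ball, and hence $F_1,\dots,F_4$, by negligible amounts. By \eqref{quad}, $F_1$ and $F_3$ are negligible. Up to a negligible error, $F_4$ is the critical value on $E^\perp$ of
\begin{equation}\label{QQ}
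\mathcal Q(\psi)=\frac12\langle L\psi,\psi\rangle-\int W\Big(\frac12\phi_A^2\psi+\frac1{24}\phi_A^4\Big).
\end{equation}
Consequently, if $r\le\e^{30}$ is a fixed power of $\e$ and $N$ is large, then for $|A|\le2r$
\begin{equation}\label{taylor}
F=F_0+\sum p_\nu|A_\nu|^2+R,\qquad|R-F_4|+r|\nabla_A(R-F_4)|=o(r^4),
\end{equation}
and $|F_4|\le C\e^{-20}|A|^4$.

\subsection{The quartic term}

\begin{proposition}\label{quartic}
Suppose that $A_\nu=0$ unless $|\mu^\nu|\le\e$. Let $q_j$ be the squared modulus of the only possibly nonzero coefficient on $\gamma_j$. Then
\[
F_4(\xi,A)=\frac1{32}\mathcal B(q)+o(|A|^4).
\]
In particular, in case (A) we have $F_4=-(\beta_1/64+o(1))|A|^4$ for such $A$.
\end{proposition}

\begin{proof}
Let $|A|=1$. After adding a constant to $\theta$, near $\gamma_j$ we have $\phi_A=q_j^{1/2}(\phi_0+\e\phi_1+\cdots)$ with $\phi_0=S\cos\theta$. Put
\[
\psi_0=\tfrac14(\phi_0^2-1),\qquad\varpi=\tfrac1{12}\phi_0^3 .
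\]
The metric $S^2(d\eta^2+d\theta^2)$ is that of the unit sphere, and $\phi_0$ is a Cartesian coordinate on it. From this one checks that
\begin{equation}\label{ids}
L_0\psi_0=S^2\phi_0^2,\qquad L_0\varpi=2S^2\big(\phi_0\psi_0+\tfrac16\phi_0^3\big).
\end{equation}

\emph{Step 1: an approximate critical point of $\mathcal Q$.} Let $\psi^0=\frac14\tilde q\,(\chi_\e\phi_0^2-1)$. Note that $P\tilde q=0$ in both (A) and (B), so $P\psi^0=O(\e)$. By \eqref{L01} and \eqref{ids},
\[
\mathsf r^0:=\tfrac12W\phi_A^2-L\psi^0=\e^{-1}\chi_\e\mathsf r_1(y,\eta,\theta)-\tfrac14\Delta\tilde q+O_{L^2}(\e^{1/2}).
\]
The function $\mathsf r_1$ is rapidly decreasing and even in $\eta$, and contains only the harmonics $0,\pm2$.

Solve $L_0\psi_1=\mathsf r_1$. On the harmonics $\pm2$ the operator $L_0$ is invertible. On the harmonic $0$ take an even solution, and remove its linear growth with a multiple of $1-\eta T$. Thus $\psi_1$ is the sum of a function $c(y)$ and a rapidly decreasing function. Extend $c$ smoothly to $M$, independently of $t$ near $\gamma$, and put $\psi^1=c+\chi_\e(\psi_1-c)$. Then
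\[
\mathsf r^1:=\mathsf r^0-\e L\psi^1=-\tfrac14\Delta\tilde q+O_{L^2}(\e^{1/2}).
\]
The function $\psi^0+\e\psi^1$ contains only even harmonics, so it is orthogonal to $E$ up to a negligible error. Up to such an error, therefore,
\[
F_4=\mathcal Q(\psi^0+\e\psi^1)-\tfrac12\langle\mathsf r^1,\mathcal G\mathsf r^1\rangle .
\]
Since $\mathsf r^0$ and $\mathsf r^1$ are bounded in $L^1$, we have $\mathcal Q(\psi^0+\e\psi^1)=\mathcal Q(\psi^0)+O(\e)$. Using \eqref{green} and averaging in $\theta$, we obtain
\begin{equation}\label{F4}
F_4=\frac1{32}\int|\nabla\tilde q|^2-\frac1{32}\int\Delta\tilde q\;Q^{-1}\Delta\tilde q+\sum_jq_j^2\int_{\gamma_j}(\e^{-1}\mathcal D_0+\mathcal D_1)\,dy+o(1).
\end{equation}
Here $\mathcal D_0$ and $\mathcal D_1$ are the first two coefficients of the inner integrand of $\mathcal Q(\psi^0)$, averaged in $\theta$ and integrated in $\eta$. We denote this operation by $[\,\cdot\,]$.

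\emph{Step 2: the coefficients.} We have $[S^2\phi_0^2]=\frac23$ and $[S^2\phi_0^4]=\frac25$. By \eqref{ids},
\[
\mathcal D_0=-\big[S^2(\tfrac12\phi_0^2\psi_0+\tfrac1{12}\phi_0^4)\big]=-\tfrac5{24}\cdot\tfrac25+\tfrac18\cdot\tfrac23=0 .
\]
At the next order,
\[
\mathcal D_1=\tfrac12[\psi_0L_1\psi_0]-\big[2S^2U_1(\tfrac12\phi_0^2\psi_0+\tfrac1{24}\phi_0^4)\big]-[\phi_1L_0\varpi].
\]
By hypothesis $\mu_0=O(\e)$, so $L_0\phi_1=-L_1\phi_0+O(\e)$. The last term thus equals $[\varpi L_1\phi_0]+O(\e)$. Inserting \eqref{L01}, we get
\[
\mathcal D_1=\tfrac34\vartheta'\big[\phi_0^2(\partial_\theta\phi_0)^2\big]-\tfrac1{16}\big[S^2U_1(9\phi_0^4-6\phi_0^2+1)\big]+O(\e).
\]
Now $[\phi_0^2(\partial_\theta\phi_0)^2]=\frac16$, and $\vartheta'=\frac12\int S^4U_1\,d\eta+O(\e)$ by \eqref{mu}. Hence
\[
\mathcal D_1=-\frac1{16}\int U_1\Big(S^2-4S^4+\frac{27}8S^6\Big)d\eta+O(\e).
\]
The expression in parentheses is $(\partial_\eta^2+2S^2)(\frac14S^2-\frac3{16}S^4)$. Integrating by parts and using \eqref{U1}, we find
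\[
\mathcal D_1=-\frac{\hat a}{16}\int\Big(\frac14S^2-\frac3{16}S^4\Big)d\eta+O(\e)=-\frac{\hat a}{64}+O(\e).
\]
Finally $\int_{\gamma_j}\hat a\,dy=\beta_j$, and the first two terms of \eqref{F4} are conformally invariant. Comparison with \eqref{B} ends the proof.
\end{proof}

\subsection{Critical points of almost even functions}

If a function is even in $A$, its interior minimum on $\{A=0\}$ is a critical point. The next lemma is a stable version of this fact.

\begin{lemma}\label{BU}
Let $D$ be a compact manifold with boundary, let $\mathcal V\subset D\times\R^d$ be a vector subbundle, and let $G\in C^\infty(\mathcal V)$ and $\delta>0$. Suppose that:
\begin{itemize}
\item[(a)] $\min_DG(\cdot,0)=0$;
\item[(b)] $|G(\xi,A)-G(\xi,-A)|\le\tau:=\delta/(d+2)$ on $\mathcal V$;
\item[(c)] the set $\{|G|\le2\delta\}$ is compact, and $\nabla_AG\ne0$ at its points over $\partial D$.
\end{itemize}
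Then $G$ has a critical point in $\{|G|\le2\delta\}$.
\end{lemma}

\begin{proof}
Suppose not. By (c) and a partition of unity there is a compactly supported vector field $X$, tangent to $\partial\mathcal V$, with $dG(X)\le0$ everywhere and $dG(X)=-2\delta$ on $\{|G|\le\delta\}$. Its flow $\sigma_t$ takes $\{G\le\delta\}$ into $\{G\le-\delta\}$ at time $1$.

Let $\iota(\xi,A)=(\xi,-A)$. For $0\le j\le d+1$ we construct continuous maps $f_j\colon[-1,1]^j\to\mathcal V$ with $f_j(-x)=\iota f_j(x)$ and
\[
G\circ f_j\le j\tau\ \text{ on the cube},\qquad G\circ f_j\le-\delta+j\tau\ \text{ on its boundary}.
\]
Let $f_0$ be a minimum point in (a). Given $f_j$, set
\[
f_{j+1}(x,t)=\sigma_tf_j(x),\qquad f_{j+1}(-x,-t)=\iota\sigma_tf_j(x),\qquad0\le t\le1 .
\]
The two formulas agree at $t=0$. The flow does not increase $G$, and $\iota$ increases it by at most $\tau$. So $f_{j+1}$ has the required properties.

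On the boundary of $[-1,1]^{d+1}$ we have $G\circ f_{d+1}<0$. By (a), the component $A$ of $f_{d+1}$ does not vanish there. It is an odd map $S^d\to\R^d\setminus\{0\}$, contradicting the Borsuk--Ulam theorem.
\end{proof}

\subsection{Conclusion of the proof}

\subsubsection{Case (A)}
Subtract a constant from $F$ so that $\min_DF_0=0$. By \eqref{lim} and Proposition \ref{family}, $F_0\to\infty$ on $\partial D$. Let $r=\e^{30}$, $\Lambda=\e^{-21}$ and $\chi=\chi(|A|/r)$. With $R$ as in \eqref{taylor}, define on all of $\mathcal V$
\[
G=F_0+\sum p_\nu|A_\nu|^2+\chi R-(1-\chi)\Lambda|A|^4 .
\]
Then $G=F$ for $|A|\le r$, and $G\to-\infty$ as $|A|\to\infty$. Also $|G(\xi,A)-G(\xi,-A)|=o(r^4)$ uniformly. We claim that there is $c_0>0$ such that
\begin{equation}\label{AR}
\nabla_AG(\xi,A)=0\ \text{ and }\ |A|\ge r\quad\Longrightarrow\quad G(\xi,A)\ge F_0(\xi)+c_0r^4 .
\end{equation}

At such a point we may subtract $\frac12A\cdot\nabla_AG$ from $G$, which removes the quadratic term:
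\[
G-F_0=\chi\big(R-\tfrac12A\cdot\nabla_AR\big)+(1-\chi)\Lambda|A|^4-\tfrac12(A\cdot\nabla_A\chi)\big(R+\Lambda|A|^4\big).
\]
The last term is nonnegative, and the claim is clear if $|A|\ge2r$.

If $r\le|A|\le2r$, the equation $\nabla_AG=0$ gives $|p_\nu||A_\nu|\le C\Lambda r^3=C\e^{39}r$ for every $\nu$. For the largest coefficient $A_\nu$ we get $|\mu^\nu|\le C\e^{39}$. As $\gamma$ is connected, all other modes have $|\mu|\ge1$, so their coefficients are $O(\e^{39}r)$. Discarding them changes $F_4$ by $O(\e^{19}r^4)$. By \eqref{taylor} and Proposition \ref{quartic},
\[
R-\tfrac12A\cdot\nabla_AR=-F_4+o(r^4)=\Big(\frac{\beta_1}{64}+o(1)\Big)|A|^4 .
\]
This proves \eqref{AR}.

Take $\delta=c_0r^4/4$. Conditions (a) and (b) of Lemma \ref{BU} hold for small $\e$. Condition (c) follows from \eqref{AR}, since $G$ is large for $\xi\in\partial D$ and $|A|\le r$. So $G$ has a critical point $(\xi,A)$ with $|G|\le2\delta$. By \eqref{AR} we have $|A|<r$, and it is a critical point of $F$. At this point $F_0(\xi)=o(1)$. By \eqref{lim}, $\xi$ approaches the set of minimum points of $e$ as $\e\to0$, and there $\gamma_\xi\in\mathcal X$ and $K_\xi=K_{\gamma_\xi}$.

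\subsubsection{Case (B)}
Let $k$ be the number of components of $\gamma$. At most $k$ of the numbers $p_\nu$ are small. The intervals $(\e r^2,\e^{-50}r^2)$, with $r=\e^{30i}$ and $i=1,\dots,k+1$, are disjoint. So we can choose $r$ for which the interval contains no $|p_\nu|$.

We claim that the odd map
\[
\mathcal M(A)=\nabla\Big(\sum p_\nu|A_\nu|^2+F_4\Big)
\]
satisfies $|\mathcal M|\ge cr^3$ on $\{|A|=r\}$. Suppose that $\mathcal M(A)=o(r^3)$ along a sequence. The coefficients with $|p_\nu|\ge\e^{-50}r^2$ are then $O(\e^{30}r)$, and discarding them changes $\nabla F_4$ by $o(r^3)$. On the remaining modes $|p_\nu|\le\e r^2$, and Proposition \ref{quartic} applies. Since $F_4$ is a polynomial, the expansion can be differentiated along these modes. Passing to a limit of $A/r$, we obtain $q\ne0$ with $\partial_{q_j}\mathcal B(q)=0$ whenever $q_j\ne0$. So a principal minor of $\mathcal B$ vanishes, contrary to Lemma \ref{generic}.

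By Borsuk's theorem $\mathcal M$ has odd degree on the ball $\{|A|<r\}$. By \eqref{taylor} so does $\nabla F$. Hence $F$ has a critical point in this ball.

\subsubsection{The asymptotic behavior}
In both cases we have found a solution of \eqref{mf} for every small $\e$, with $\|v-\bar v\|_\infty\le C\e^5$. Since $\e\bar v+K_\xi\to0$ uniformly, (i) follows. Moreover
\[
\frac{Ve^u}{\int_MVe^u\,dA_g}\,dA_g=\e^{-1}e^{v}\,dA_{\hat g}=(1+o(1))\,\e W\,dA_{\hat g}.
\]
This density is $O(\rho)$. As $\int2S^2\,d\eta=4$, along a subsequence on which $\xi$ converges the measure tends to $4\,dy$ on the limit curve. In the metric $g$ this is $2|\nabla K_\gamma|\,\mathcal H^1|_\gamma$, which proves (ii).

Finally, the families $\mathcal X$ of Lemma \ref{conn} are compact and lie in distinct homology classes. So the corresponding solutions are distinct for large $\rho$. Theorems \ref{main} and \ref{sphere} are proved. \qed

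\begin{thebibliography}{99}
\bibitem{ABC} N. Alikakos, P. Bates and X. Chen, \emph{Convergence of the Cahn--Hilliard equation to the Hele-Shaw model}, Arch. Rational Mech. Anal. 128 (1994).
\bibitem{BB} A. Bahri and H. Berestycki, \emph{A perturbation method in critical point theory and applications}, Trans. Amer. Math. Soc. 267 (1981).
\bibitem{BM} H. Brezis and F. Merle, \emph{Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}, Comm. Partial Differential Equations 16 (1991).
\bibitem{CKT} S. Chanillo, C. Kenig and T. To, \emph{Regularity of the minimizers in the composite membrane problem in $\R^2$}, J. Funct. Anal. 255 (2008).
\bibitem{CL1} C.-C. Chen and C.-S. Lin, \emph{Sharp estimates for solutions of multi-bubbles in compact Riemann surfaces}, Comm. Pure Appl. Math. 55 (2002).
\bibitem{CL2} C.-C. Chen and C.-S. Lin, \emph{Topological degree for a mean field equation on Riemann surfaces}, Comm. Pure Appl. Math. 56 (2003).
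\bibitem{DKW} M. del Pino, M. Kowalczyk and J. Wei, \emph{Concentration on curves for nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. 60 (2007).
\bibitem{DPV} M. del Pino, A. Pistoia and G. Vaira, \emph{Large mass boundary condensation patterns in the stationary Keller--Segel system}, J. Differential Equations 261 (2016).
\bibitem{Dj} Z. Djadli, \emph{Existence result for the mean field problem on Riemann surfaces of all genuses}, Commun. Contemp. Math. 10 (2008).
\bibitem{HHOO} B. Helffer, M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof and M. Owen, \emph{Nodal sets for groundstates of Schr\"odinger operators with zero magnetic field in non simply connected domains}, Comm. Math. Phys. 202 (1999).
\bibitem{KPRV} M. Kowalczyk, A. Pistoia, P. Rybka and G. Vaira, \emph{Free boundary problems arising in the theory of maximal solutions of equations with exponential nonlinearities}, arXiv:1808.00125.
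\bibitem{KPV} M. Kowalczyk, A. Pistoia and G. Vaira, \emph{Maximal solution of the Liouville equation in doubly connected domains}, arXiv:1808.00127.
\bibitem{Kr} M. A. Krasnosel'skii, \emph{Topological Methods in the Theory of Nonlinear Integral Equations}, Pergamon, 1964.
\bibitem{Li} Y. Y. Li, \emph{Harnack type inequality: the method of moving planes}, Comm. Math. Phys. 200 (1999).
\bibitem{MM} A. Malchiodi and M. Montenegro, \emph{Boundary concentration phenomena for a singularly perturbed elliptic problem}, Comm. Pure Appl. Math. 55 (2002).
\bibitem{Mi} C. Miranda, \emph{Sulle propriet\`a di regolarit\`a di certe trasformazioni integrali}, Atti Accad. Naz. Lincei Mem. 7 (1965).
\bibitem{MW} R. Monneau and G. S. Weiss, \emph{An unstable elliptic free boundary problem arising in solid combustion}, Duke Math. J. 136 (2007).
\bibitem{PW} E. Parini and T. Weth, \emph{Existence, unique continuation and symmetry of least energy nodal solutions to sublinear Neumann problems}, Math. Z. 280 (2015).
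\bibitem{RT} T. Ricciardi and G. Tarantello, \emph{On a periodic boundary value problem with exponential nonlinearities}, Differential Integral Equations 11 (1998).
\bibitem{So} C. Sour
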